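\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\C}{\mathbb C}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Inv}{Inv}

\begin{document}

\title{Side lengths of polygons in symmetric spaces\\
and descent cycling in the Weyl group}
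\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The vector valued side lengths of $n$-gons in a symmetric space of
noncompact type fill a polyhedral cone. Kapovich, Leeb and Millson
described it by Schubert calculus, and Belkale, Kumar and Ressayre
identified its facets by a deformed Schubert calculus. We describe the
cone and its facets in terms of the Weyl group alone, by one rule for all
types. The inequalities arise from the ordinary triangle inequality by
repeated use of Knutson's descent cycling, and one linear equation selects
the irredundant ones. This gives a recursion on the rank whose output is
exactly the minimal system. Cohomology-free descriptions of that system
were known in types $A$, $B$, $C$ and in rank two. We also prove that every
Levi-movable Schubert problem with one solution can be reduced to the
trivial problem by descent cycling.
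\end{abstract}

\tableofcontents

\section{Introduction}

In 1962 Horn \cite{Horn} proposed an answer to Weyl's question about the
spectra of Hermitian matrices $A,B,C$ with $A+B+C=0$. His answer, confirmed
by Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, is a list of linear
inequalities produced by an elementary recursion. The inequalities can also
be indexed by intersections of Schubert classes, but no intersection number
has to be computed in order to write them down.

The question makes sense for every symmetric space $X=G/K$ of noncompact
type. Let $\fa$ be a maximal flat, $W$ the Weyl group and $\De\subset\fa$
the Euclidean Weyl chamber. An oriented segment in $X$ is determined up to
the action of $G$ by a vector in $\De$, its {\em $\De$-length}. Throughout,
$n\geq3$, and $\cP_n(X)\subset\De^n$ is the set of $\De$-side lengths of
closed $n$-gons in $X$. Weyl's question is the case $G=SL(m,\C)$, $n=3$.

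Kapovich, Leeb and Millson \cite[Theorem 1.3]{KLM} proved that $\cP_n(X)$
is cut out by the {\em stability inequalities}, which are indexed by the
products of Schubert classes equal to the point class in the mod~$2$
homology of the Grassmannians of $G$. They pointed out that this system
depends on the Schubert calculus although its solution set depends only
on $W$. This raises the following question.

\medskip\noindent
{\bf Problem.} {\em Find the minimal system of inequalities for $\cP_n(X)$
by a rule which involves only the Weyl group.}

\medskip
We solve it for all $X$ and $n$. Let $S$ be the set of simple reflections,
$\ell$ the length function and $w_0$ the longest element of $W$. Recall
that $s\in S$ is a {\em descent} of $w$ if $\ell(ws)<\ell(w)$. The following
operation was introduced by Knutson \cite{Kn}.

\begin{dfn}
Let $u=(u_1,\dots,u_n)\in W^n$, and suppose that $s\in S$ is a descent of
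exactly one entry $u_i$. To {\em cycle the descent} is to choose $j\neq i$
and to replace $u_i,u_j$ by $u_is,u_js$. We write $\cD_n(W)$ for the set of
tuples which can be reached from $(w_0,e,\dots,e)$ by such steps.
\end{dfn}

Choose any reduced root system $\Phi\subset\fa$ with Weyl group $W$. Let
$\om_s$, $s\in S$, be its fundamental coweights, which span the edges of
$\De$, and let $\rho$ be half the sum of its positive roots.

\begin{thm}[Stability inequalities by descent cycling]
\label{thm:main}
A point $h\in\De^n$ belongs to $\cP_n(X)$ if and only if
\begin{equation}
\label{eq:ineq}
\sum_{i=1}^n\ip{u_i\om_s}{h_i}\geq0
\end{equation}
for all $u\in\cD_n(W)$ and all $s\in S$.
\end{thm}

For $u=(w_0,e,\dots,e)$ this is the ordinary triangle inequality
$-w_0h_1\leq h_2+\dots+h_n$ in the dominance order. Thus all restrictions on
the side lengths are obtained from this one by cycling descents.

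We identify the inequality (\ref{eq:ineq}) with its normal vector
$u\om_s:=(u_1\om_s,\dots,u_n\om_s)$, and call it {\em balanced} if
\begin{equation}
\label{eq:bal}
\sum_{i=1}^n\ip{u_i\om_s}{\rho}=(n-2)\ip{\om_s}{\rho}.
\end{equation}
For $J\subset S$ let $W_J$ be the subgroup generated by $J$, let $\om_t^J$,
$t\in J$, be its fundamental coweights, and let $W^J$ be the set of shortest
representatives of the cosets in $W/W_J$. Tuples are multiplied entrywise.

\begin{thm}[The minimal system]
\label{thm:min}
(i) The unique minimal system of inequalities defining $\cP_n(X)$ inside
$\De^n$ is
\[
\cF_n(W):=\{u\om_s:\ u\in\cD_n(W),\ s\in S,\ u\om_s\text{ balanced}\}.
\]

(ii) $\cF_n(W)$ is the smallest subset of $\fa^n$ with the following two
properties.
\begin{enumerate}
\item[(a)] For each $s\in S$ it contains the $n$ tuples with one entry
$w_0\om_s$ and all other entries $\om_s$.
\item[(b)] Suppose that it contains $x\om_s$, where $J=S-\{s\}$ and
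$x\in(W^J)^n$, and that $v\om_t^J\in\cF_n(W_J)$, where $t\in J$ and
$v\in W_J^n$. If $xv\om_t$ is balanced, then it contains $xv\om_t$.
\end{enumerate}
\end{thm}

Part (ii) is a recursion on the rank which never lists a redundant
inequality. It requires one test of (\ref{eq:bal}) for each pair consisting
of a member of $\cF_n(W)$ and a member of the corresponding $\cF_n(W_J)$.
The auxiliary root system can be eliminated: in (\ref{eq:bal}) one may
replace $\rho$ by the sum of the positive unit normals to the reflection
hyperplanes (Remark \ref{rem:unit}).

There is a consequence for Schubert calculus itself. Let $G$ be the complex
semisimple group with root system $\Phi$, and let $P_I$ be the standard
parabolic subgroup with Weyl group $W_I$. Let $w_I$ be the longest element
of $W_I$, and for $w\in W^I$ let $[\Omega_w]\in H^{2\ell(w)}(G/P_I)$ be the
Schubert class. We write $\odot_0$ for the Belkale--Kumar product \cite{BK}.

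\begin{thm}[Schubert problems with one solution]
\label{thm:schubert}
Let $I\subset S$ and $x\in(W^I)^n$. Then
$[\Omega_{x_1}]\odot_0\dots\odot_0[\Omega_{x_n}]=[pt]$ if and only if
$(x_1w_I,x_2,\dots,x_n)\in\cD_n(W)$ and $x\om_s$ is balanced for all
$s\notin I$.
\end{thm}

On an ordinary Grassmannian $\odot_0$ is the cup product. So every
Littlewood--Richardson coefficient equal to one is reduced by descent
cycling to the trivial problem. Knutson \cite{Kn} had shown that descent
cycling preserves intersection numbers and yields Monk's rule, and had asked
which other problems with one solution it reaches. Together with Proposition
\ref{prop:building}, the theorem shows that all the problems in it can be
solved in every spherical building of type $W$, by successive projections to
panels. For ordinary Grassmannians, explicit solutions by sums and
intersections of subspaces were constructed with honeycombs by Bercovici,
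Collins, Dykema, Li and Timotin \cite{BCDLT}.

\medskip
Let us compare these results with earlier work. The minimal system for
$SL(m,\C)$ was determined by Knutson, Tao and Woodward \cite{KTW}. For a
general complex group, Belkale and Kumar \cite{BK} showed that one needs only
the stability inequalities whose $\odot_0$-product is $[pt]$, and Ressayre
\cite{R1} showed that none of these can be omitted; see the survey
\cite{Ku}. The set $\cF_n(W)$ is therefore their system, and what is new
here is the rule which generates it. Their criterion requires deciding
whether an intersection number equals one. Belkale and Kumar \cite{BK2} gave
a redundant cohomology-free system in types $B$ and $C$, and Ressayre
\cite{R2} gave a cohomology-free algorithm for the minimal system in types
$A$, $B$ and $C$. Both work by reduction to type $A$. In rank two there are
descriptions in terms of the Coxeter complex by Berenstein and Kapovich
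\cite{BeKa} and Ramos-Cuevas \cite{RC}. We know of no earlier
cohomology-free rule for the series $D$, or for the types $E$ and $F$.

The proof has a local and a global part. The local part shows that two
facets of $\cP_n(X)$ which meet at a regular point correspond to two vertices
of one chamber, and that their intersection comes from a facet in smaller
rank. It uses a second variation argument of the kind that goes back to
\cite{Horn}. For complex groups this local structure is known from the work
of Brion \cite{Br} and Ressayre \cite{R1}; we give a direct proof which
covers real groups as well. The global part shows that every facet of the
minimal system can be joined to an ordinary triangle inequality through such
intersections. Theorem \ref{thm:main} then follows by induction on the rank.
Schubert calculus and the theorems of \cite{BK,R1} enter the proof of Theorem
\ref{thm:min} at one point, to show that balanced inequalities are
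irredundant.

Our recursion does not have the literal form of Horn's, in which an
inequality is accepted by testing one explicit point against a cone of
smaller rank. We do not settle whether a recursion of that form exists in all
types, and we give no useful bound on the number of cycling steps.

\medskip
Section \ref{sec:prelim} collects the background. The necessity of the
inequalities is proved in section \ref{sec:nec}, the local analysis is carried
out in section \ref{sec:local}, and Theorem \ref{thm:main} is completed in
section \ref{sec:global}. Theorems \ref{thm:min} and \ref{thm:schubert} are
proved in section \ref{sec:schubert}. Section \ref{sec:ex} contains two
examples.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Infinitesimal symmetric spaces}

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition and $\theta$ the Cartan
involution. We regard $\fa$ as a maximal abelian subspace of $\fp$. We use
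the scalar product $\ip{Y}{Y'}=-\kappa(Y,\theta Y')$ on $\fg$, where $\kappa$
is the Killing form, so that $\ad A$ is symmetric for $A\in\fp$. The
$K$-orbit of $A\in\fp$ meets $\De$ in one point $\sigma(A)$. The map $\sigma$
is smooth on the set of regular elements, and $\sigma(-A)=\sigma(A)^\sharp$,
where $h^\sharp:=-w_0h$. We need the following standard fact
\cite[Ch.~VII, \S2]{He}.

\begin{lem}
\label{lem:conj}
If $k\in K$ maps a subset $E\subset\fa$ into $\fa$, then $k$ agrees on $E$
with an element of $W$.
\end{lem}

For $J\subset S$ let $\fa_J$ be the span of the simple roots $\alpha_t$,
$t\in J$, and let $\pi_J:\fa\to\fa_J$ be the orthogonal projection. Then
$\fa_J^\perp$ is spanned by the $\om_s$ with $s\notin J$, and
$\om_t^J=\pi_J\om_t$ for $t\in J$. If $\xi\in\De$ has stabilizer $W_J$, then
the centralizer of $\xi$ in $\fp$ is $\fa_J^\perp\oplus\fp_J$. Here $\fp_J$ is
the tangent space of a symmetric space $X_J$ of noncompact type (a point if
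$J=\emptyset$) with maximal flat $\fa_J$, Weyl group $W_J$ and chamber
$\De_J$. Its isotropy action is induced by a subgroup $K_J\subset K$ which
fixes $\fa_J^\perp$ pointwise. If $w\in W^J$ and $h$ is an interior point of
$\De$, then $\pi_Jw^{-1}h$ is an interior point of $\De_J$.

\subsection{The side length cone}

The following is all that we use from \cite{KLM}; see Theorems 1.1, 1.3 and
5.3 there.

\begin{thm}[Kapovich--Leeb--Millson]
\label{thm:klm}
The set $\cP_n(X)$ is a convex polyhedral cone. For $h\in\De^n$ the following
are equivalent:
\begin{enumerate}
\item[(i)] $h\in\cP_n(X)$.
\item[(ii)] There are $A_i\in\fp$ with $\sigma(A_i)=h_i$ and
$A_1+\dots+A_n=0$.
\item[(iii)] There are points $\xi_i$ in the Tits boundary of $X$, of type
$h_i/\|h_i\|$ if $h_i\neq0$, such that
$\sum_i\|h_i\|\cos\angle_{Tits}(\xi_i,\eta)\leq0$ for every point $\eta$ of the
Tits boundary.
\end{enumerate}
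\end{thm}

By (ii), $\cP_n(X)$ is invariant under
$h\mapsto h^\sharp:=(h_1^\sharp,\dots,h_n^\sharp)$.

For $\la,h\in\fa^n$ put $\la\cdot h=\sum_i\ip{\la_i}{h_i}$, and for $u\in W^n$
and $\xi\in\fa$ put $u\xi=(u_1\xi,\dots,u_n\xi)$. Let
\[
\cP^\vee=\{\la\in\fa^n:\ \la\cdot h\geq0\text{ for all }h\in\cP_n(X)\}
\]
be the dual cone. The {\em normal cone} at $h\in\cP_n(X)$ is its face
$N_h=\{\la\in\cP^\vee:\la\cdot h=0\}$. We call the interior points of $\De^n$
{\em regular}. A face of $\cP_n(X)$ is {\em regular} if it contains a regular
point; its regular points are then open and dense in it. By convexity, every
other face lies in a {\em wall} $\{\ip{\alpha_s}{h_i}=0\}$ of $\De^n$.

\subsection{Descent cycling}

Each cycling step can be undone by another one, so $\cD_n(W)$ is an
equivalence class.

\begin{lem}
\label{lem:dc}
(i) $\cD_n(W)$ contains $(w,w_0w,e,\dots,e)$ for all $w\in W$, and it is
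invariant under permutations of the entries.

(ii) Let $J\subset S$ and $x\in(W^J)^n$. If $xv\in\cD_n(W)$ for one
$v\in\cD_n(W_J)$, then this holds for all $v\in\cD_n(W_J)$.
\end{lem}

\begin{proof}
(i) Every $s\in S$ is a descent of exactly one of $w$ and $w_0w$. Cycling it
between the first two entries replaces $w$ by $ws$. This proves the first
claim. In particular $(e,w_0,e,\dots,e)\in\cD_n(W)$, and in the same way $w_0$
can be moved to any other position. This proves the second claim.

(ii) An element $t\in J$ is a descent of $x_iv_i$ if and only if it is a
descent of $v_i$. So multiplication by $x$ takes cycling steps in $W_J^n$ to
cycling steps in $W^n$.
\end{proof}

\section{Descent cycling in spherical buildings}
\label{sec:nec}

For chambers $C,C'$ of a spherical building of type $W$ we write
$\delta(C,C')=w$ if an apartment chart sends $C$ to $\De$ and $C'$ to $w\De$.
As $C''$ runs through the $s$-panel of $C'$, the position $\delta(C,C'')$
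stays in $\{w,ws\}$. It takes the shorter of these values at exactly one
chamber, the {\em projection} of $C$ to the panel \cite[Ch.~5]{AB}. For
generic flags in $\C^m$ the following construction appears in \cite{Kn}.

\begin{prop}
\label{prop:building}
Let $C_1,\dots,C_n$ be arbitrary chambers in a spherical building of type $W$,
and let $u\in\cD_n(W)$. Then there is a chamber $C$ with
$\delta(C_k,C)\leq w_0u_k$ in the Bruhat order for all $k$. It is obtained
from $C_1$ by repeatedly projecting one of the $C_k$ to a panel of the current
chamber.
\end{prop}

\begin{proof}
For $u=(w_0,e,\dots,e)$ take $C=C_1$. Suppose that $C$ works for $u$, and that
$u'$ is obtained by cycling the descent $s$ to the $j$-th entry. Then $s$ is a
descent of $u'_j$ and of no other entry of $u'$. So $w_0u'_k$ is the shorter
element of the coset $w_0u_k\{e,s\}$ if $k=j$, and the longer one if $k\neq j$.

Let $C'$ be the projection of $C_j$ to the $s$-panel of $C$. Then
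$\delta(C_k,C')\in\delta(C_k,C)\{e,s\}$ for all $k$, and for $k=j$ it is the
shorter element of this coset. Passing to the shorter element of a coset, and
passing to the longer one, both preserve the Bruhat order. Hence
$\delta(C_k,C')\leq w_0u'_k$ for all $k$.
\end{proof}

\begin{cor}
\label{cor:nec}
If $u\in\cD_n(W)$ and $s\in S$, then $u\om_s\in\cP^\vee$.
\end{cor}

\begin{proof}
Let $h\in\cP_n(X)$. Take $\xi_i$ as in Theorem \ref{thm:klm}(iii), chambers
$C_i\ni\xi_i$, and $C$ as in the proposition. Put $d_i=\delta(C_i,C)$. Since
$d_i\leq w_0u_i$, the vector $d_i\om_s-w_0u_i\om_s$ is a nonnegative
combination of positive roots. Applying Theorem \ref{thm:klm}(iii) to the
vertex $\eta$ of $C$ corresponding to $\om_s$, we get
\[
0\geq\sum_i\ip{d_i\om_s}{h_i}\geq\sum_i\ip{w_0u_i\om_s}{h_i}
=-\,u\om_s\cdot h^\sharp .
\]
The claim follows because $\cP_n(X)$ is $\sharp$-invariant.
\end{proof}

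\section{The side length cone near a regular point}
\label{sec:local}

\subsection{The second variation}

For $\mu\in\fa$ consider the $K$-invariant function
$f_\mu(A)=\ip{\mu}{\sigma(A)}$ on $\fp$. For $Y\in\fg$ put
$\hat Y=Y-\theta Y\in\fp$.

\begin{lem}
\label{lem:hess}
Let $A=kh$, with $k\in K$ and $h$ in the interior of $\De$. The gradient of
$f_\mu$ at $A$ is $Z=k\mu$. Let $\fz\subset k\fa$ be a subspace containing $Z$,
and let $\fg_\gamma$ be the weight space for a nonzero weight $\gamma$ of $\fz$
on $\fg$. Then $\ad A$ restricts to an invertible operator on $\fg_\gamma$, and
\[
D^2f_\mu(A)(\hat Y,\hat Y)=2\,\gamma(Z)\,\ip{(\ad A)^{-1}Y}{Y}
\qquad\text{for }Y\in\fg_\gamma .
\]
\end{lem}

\begin{proof}
The gradient is perpendicular to the orbit $KA$, so it lies in $k\fa$. On
$k\De$ the function is $\ip{k\mu}{\cdot}$. This gives the first claim.

Let $\beta$ be a restricted root for $k\fa$, let $Y\in\fg_\beta$, and put
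$T=Y+\theta Y\in\fk$. Then $[T,H]=-\beta(H)\hat Y$ for $H\in k\fa$.
Differentiating the identity $\nabla f_\mu(e^{\tau T}A)=e^{\tau T}Z$ at
$\tau=0$ shows that $\hat Y$ is an eigenvector of the Hessian, with eigenvalue
$\beta(Z)/\beta(A)$. Note that $\beta(A)\neq0$ since $A$ is regular.

The space $\fg_\gamma$ is the sum of the $\fg_\beta$ with
$\beta|_{\fz}=\gamma$, and no two of these roots are opposite. So if
$Y=\sum Y_\beta\in\fg_\gamma$, the vectors $\hat Y_\beta$ are orthogonal and
$\|\hat Y_\beta\|^2=2\|Y_\beta\|^2$. The formula follows.
\end{proof}

For $w\in W$ let $\Inv(w)=\{\beta\in\Phi^+:w\beta<0\}$. The sum of the roots in
$\Inv(w)$ is $\rho-w^{-1}\rho$. Hence $u\om_s$ is balanced if and only if
\begin{equation}
\label{eq:bal2}
\sum_{i=1}^n\ \sum_{\beta\in\Inv(u_i)}\ip{\beta}{\om_s}
=\sum_{\beta\in\Phi^+}\ip{\beta}{\om_s}.
\end{equation}

\begin{prop}
\label{prop:normal}
Let $h\in\cP_n(X)$ be regular.

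(i) There is $u\in W^n$ such that $N_h\subset\{u\xi:\xi\in\De\}$.

(ii) If $G$ is the complex group with root system $\Phi$, then every element of
$N_h$ of the form $u\om_s$ is balanced.
\end{prop}

\begin{proof}
Choose $A_i=k_ih_i$ with $\sum A_i=0$. For $\la\in N_h$ the function
$\sum_if_{\la_i}(A'_i)$ is nonnegative on the vector space
$\{A'\in\fp^n:\sum A_i'=0\}$, and it vanishes at $(A_1,\dots,A_n)$. Its first
derivative there is zero, which by Lemma \ref{lem:hess} means that
\begin{equation}
\label{eq:crit}
k_1\la_1=\dots=k_n\la_n=:Z_\la .
\end{equation}
The vectors $Z_\la$, $\la\in N_h$, form a convex cone $E$. Its span $\fz$ lies
in every $k_i\fa$.

Let $\gamma$ be a nonzero weight of $\fz$ on $\fg$, and put
$d=\dim\fg_\gamma$. The quadratic form
\[
Q_\gamma(Y_1,\dots,Y_n)=\sum_i\ip{(\ad A_i)^{-1}Y_i}{Y_i}
\]
on $\fg_\gamma^n$ is nondegenerate and does not depend on $\la$. The second
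derivative at a minimum is nonnegative, so Lemma \ref{lem:hess} gives
\begin{equation}
\label{eq:second}
\gamma(Z_\la)\,Q_\gamma\geq0\quad\text{on}\quad
V_\gamma:=\{(Y_i)\in\fg_\gamma^n:\ Y_1+\dots+Y_n=0\}
\end{equation}
for all $\la\in N_h$.

(i) Since $n\geq3$, we have $\dim V_\gamma=(n-1)d>nd/2$. So $Q_\gamma$ does not
vanish identically on $V_\gamma$, and (\ref{eq:second}) shows that $\gamma$
does not take both signs on $E$. It follows that no restricted root for
$k_1\fa$ takes both signs on $E$. Hence $E$ lies in a closed Weyl chamber of
$k_1\fa$, namely in any chamber containing a relative interior point of $E$.
In other words, there is $u_1\in W$ with $\la_1\in u_1\De$ for all
$\la\in N_h$. By (\ref{eq:crit}) and Lemma \ref{lem:conj} there are $w_i\in W$
with $\la_i=w_i\la_1$ for all $\la\in N_h$. Put $u_i=w_iu_1$ for $i\geq2$.

(ii) Let $\la=u\om_s\in N_h$, and suppose that $\gamma(Z_\la)>0$. By
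(\ref{eq:second}), $Q_\gamma$ is nonnegative on a subspace of codimension $d$,
so its negative index is at most $d$. On the other hand, since $\sum A_i=0$,
it vanishes on the $d$-dimensional subspace
$\{([A_1,Y],\dots,[A_n,Y]):Y\in\fg_\gamma\}$. So its negative index is exactly
$d$. This says that
\[
\sum_i\dim\bigl(\text{negative subspace of }\ad A_i\text{ on }\fg_\gamma\bigr)
=\dim\fg_\gamma .
\]
Multiply by $\gamma(Z_\la)$ and sum over all $\gamma$ with $\gamma(Z_\la)>0$.
The pair $(Z_\la,A_i)$ is $K$-conjugate to $(\om_s,u_i^{-1}h_i)$. A positive
root is negative on $u_i^{-1}h_i$ exactly if it lies in $\Inv(u_i)$, and all
root spaces have real dimension two. So the resulting identity is twice
(\ref{eq:bal2}).
\end{proof}

We call the tuples in Theorem \ref{thm:min}(ii)(a) {\em elementary}.

\begin{cor}
\label{cor:seed}
The cone $\cP_n(X)$ has nonempty interior, and every elementary tuple is the
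inner normal of a regular facet.
\end{cor}

\begin{proof}
Choose $h_2,\dots,h_n$ in the interior of $\De$ and put
$h_1=(h_2+\dots+h_n)^\sharp$. Then $h$ is a regular point of $\cP_n(X)$. By
Corollary \ref{cor:nec}, the tuples
$\epsilon_s=(w_0\om_s,\om_s,\dots,\om_s)$ lie in $N_h$. Take $u$ as in
Proposition \ref{prop:normal}(i). As $\om_s$ is the only point of $W\om_s$ in
$\De$, we have $\epsilon_s=u\om_s$ for all $s$. So $N_h$ is the simplicial cone
spanned by the $\epsilon_s$. It contains no line, hence $\cP_n(X)$ lies in no
hyperplane. Its edges are the normals of the facets through $h$. The other
elementary tuples are obtained by permuting the entries.
\end{proof}

\subsection{Regular faces and spaces of smaller rank}

For $J\subset S$ and $x\in(W^J)^n$ define the linear map
\[
\Psi_x:\fa^n\to\fa_J^n,\qquad
\Psi_x(h)=(\pi_Jx_1^{-1}h_1,\dots,\pi_Jx_n^{-1}h_n).
\]
It takes regular points of $\De^n$ to regular points of $\De_J^n$.

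\begin{lem}
\label{lem:levi}
Let $\xi\in\De$ have stabilizer $W_J$, let $x\in(W^J)^n$, and suppose that
$\la=x\xi\in\cP^\vee$. A regular point $h\in\De^n$ lies in the face
$\cP_n(X)\cap\la^\perp$ if and only if
\[
\sum_ix_i^{-1}h_i\in\fa_J\qquad\text{and}\qquad\Psi_x(h)\in\cP_n(X_J).
\]
\end{lem}

\begin{proof}
If the two conditions hold, then $\la\cdot h=0$, and suitable $K_J$-conjugates
of the vectors $x_i^{-1}h_i$ have sum zero. So $h$ lies in the face.

Conversely, let $h$ lie in the face, and take $A_i=k_ih_i$ with sum zero. After
conjugating all $A_i$ by one element of $K$, we may assume that $Z_\la=\xi$ in
(\ref{eq:crit}). Then the pair $(\xi,A_i)$ is $K$-conjugate to
$(\xi,x_i^{-1}h_i)$. In particular $A_i$ commutes with $\xi$, so it lies in
$\fa_J^\perp\oplus\fp_J$ and is $K_J$-conjugate to some
$h_i'\in\fa_J^\perp+\De_J$. By Lemma \ref{lem:conj}, an element of $W$ fixing
$\xi$ maps $h_i'$ to $x_i^{-1}h_i$. Both points lie in $\fa_J^\perp+\De_J$,
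which is a strict fundamental domain for $W_J$, so they are equal. The two
conditions are now the two components of the equation $\sum A_i=0$.
\end{proof}

\begin{cor}
\label{cor:facet}
The inner normal of a regular facet is, up to a positive factor, of the form
$x\om_s$ with unique $s\in S$ and $x\in(W^{S-\{s\}})^n$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:normal}(i) the normal has the form $x\xi$, as in Lemma
\ref{lem:levi}, with $\xi\neq0$. By that lemma the facet lies in a subspace of
codimension $|S-J|$. So $|S-J|=1$.
\end{proof}

Let $\cF(X)$ be the set of these normals $x\om_s$. Since all other facets lie
in walls, $\cF(X)$ is the unique minimal system defining $\cP_n(X)$ inside
$\De^n$. We call two of its members {\em adjacent} if the corresponding facets
meet in a regular face of codimension two.

\begin{lem}
\label{lem:adj}
Let $\la,\la'\in\cF(X)$ be adjacent. Then $\la=u\om_s$ and $\la'=u\om_t$ for
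some $u\in W^n$ and $s\neq t$. For any such $u$, put $J=S-\{s\}$ and write
$u=xv$ with $x\in(W^J)^n$ and $v\in W_J^n$. Then $v\om_t^J\in\cF(X_J)$.
\end{lem}

\begin{proof}
Let $h$ be a regular point in the relative interior of the common face. Both
normals lie in $N_h$, so the first claim follows from Proposition
\ref{prop:normal}(i).

We have $\la=x\om_s$, and the hyperplane $H=\la^\perp$ consists of the
$g\in\fa^n$ with $\sum x_i^{-1}g_i\in\fa_J$. So $\Psi_x$ maps $H$ onto
$\fa_J^n$. The vector $\om_t-\om_t^J$ is a multiple of $\om_s$ and is fixed by
$W_J$. Therefore
\[
\la'\cdot g=\sum_i\ip{v_i\om_t}{x_i^{-1}g_i}=v\om_t^J\cdot\Psi_x(g)
\qquad\text{for }g\in H .
\]
Near $h$, the facet $\cP_n(X)\cap H$ is the half-space
$\{g\in H:\la'\cdot g\geq0\}$. By Lemma \ref{lem:levi}, near $h$ it is also the
set $\{g\in H:\Psi_x(g)\in\cP_n(X_J)\}$. Since $\Psi_x|_H$ is an open map,
$\cP_n(X_J)$ coincides near the regular point $\Psi_x(h)$ with the half-space
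whose inner normal is $v\om_t^J$.
\end{proof}

\section{Relating facets and descent cycling}
\label{sec:global}

\subsection{Connecting a facet to an elementary one}

\begin{prop}
\label{prop:conn}
Every $\la\in\cF(X)$ is joined to an elementary tuple by a chain in $\cF(X)$
whose consecutive members are adjacent.
\end{prop}

\begin{proof}
The facet with normal $\la$ contains a regular point. Close to it there is a
regular $h\in\De^n$ with $\la\cdot h<0$. Choose $j$ with
$\ip{\la_j}{h_j}<0$, and consider the linear function
\[
\varphi(\mu)=\ip{\mu_j}{h_j},\qquad\mu\in\fa^n .
\]
It is negative at $\la$. It is negative at each elementary tuple $\epsilon$
whose $j$-th entry is $w_0\om_s$. It is nonnegative at the inner normals of all
walls of $\De^n$.

By Corollary \ref{cor:seed}, $\cP^\vee$ is the cone over a convex polytope
$\Pi$. The vertices of $\Pi$ correspond to the facets of $\cP_n(X)$, and its
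edges to the faces of codimension two. Up to scale, $\la$ and $\epsilon$ are
vertices of $\Pi$. The vertices with $\varphi<0$ span a connected subgraph of
the $1$-skeleton of $\Pi$, by the argument familiar from the simplex method: a
vertex at which $\varphi$ is not minimal has a neighbor with a smaller value,
and the minimizing vertices are those of one face. So $\la$ is joined to
$\epsilon$ by an edge path along which $\varphi<0$.

Consider an edge of this path and the corresponding face of $\cP_n(X)$. If this
face lay in a wall, then the inner normal of the wall, which belongs to
$\cP^\vee$, would lie in the cone over the edge. The sign of $\varphi$ excludes
this. So the face is regular, and so are the two facets containing it.
\end{proof}

\subsection{Sufficiency of the inequalities}

\begin{prop}
\label{prop:key}
Let $x\om_s\in\cF(X)$, where $J=S-\{s\}$ and $x\in(W^J)^n$. Then
$xv\in\cD_n(W)$ for all $v\in\cD_n(W_J)$.
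\end{prop}

\begin{proof}
Call $x\om_s$ {\em good} if the conclusion holds. By Lemma \ref{lem:dc}(ii) it
is enough to check it for one $v$. Elementary tuples are good: up to a
permutation we have $x=(w_0w_J,e,\dots,e)$, and we can take
$v=(w_J,e,\dots,e)$. By Proposition \ref{prop:conn} it remains to show that
goodness passes from $\la$ to an adjacent $\la'$. We use induction on the rank.
In rank one there are no adjacent pairs, by Lemma \ref{lem:adj}.

Write $\la=u\om_s$ and $\la'=u\om_t$ as in Lemma \ref{lem:adj}. Put
$J=S-\{s\}$, $J'=S-\{t\}$ and $I=J\cap J'$. The group $W_I$ fixes $\om_s$ and
$\om_t$, so we may assume that $u\in(W^I)^n$. Factor $u$ in two ways,
\[
u=xy=x'y',\qquad x\in(W^J)^n,\ y\in W_J^n,\quad
x'\in(W^{J'})^n,\ y'\in W_{J'}^n .
\]
The entries of $y$ and $y'$ lie in $W^I$. Applying Lemma \ref{lem:adj} in both
orders gives $y\om_t^J\in\cF(X_J)$ and $y'\om_s^{J'}\in\cF(X_{J'})$. Fix
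$z\in\cD_n(W_I)$. By induction,
\[
yz\in\cD_n(W_J)\qquad\text{and}\qquad y'z\in\cD_n(W_{J'}).
\]
If $\la=x\om_s$ is good, then $x'(y'z)=uz=x(yz)$ lies in $\cD_n(W)$. Hence
$\la'=x'\om_t$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequalities (\ref{eq:ineq}) are necessary by Corollary \ref{cor:nec}. By
Proposition \ref{prop:key} they include every member $x\om_s=xv\om_s$ of
$\cF(X)$, so they are sufficient.
\end{proof}

In particular, we recover the fact \cite[Theorem 1.2]{KLM} that $\cP_n(X)$, and
with it $\cF(X)$, depends only on $W$.

\section{Comparing descent cycling with Schubert calculus}
\label{sec:schubert}

By the last remark we may now assume that $G$ is the complex group with root
system $\Phi$. Let $B$ and $B^-$ be opposite Borel subgroups. For $w\in W^I$ the
Schubert variety $\Omega_w\subset G/P_I$ is the closure of the cell
$B^-wP_I/P_I$, and it has codimension $\ell(w)$. For $x\in(W^I)^n$ put
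\[
c_I(x)=\int_{G/P_I}[\Omega_{x_1}]\cdots[\Omega_{x_n}],
\]
and write $c=c_\emptyset$.

\subsection{The Belkale--Kumar product}

Let us call $x\in(W^I)^n$ {\em rigid for $G/P_I$} if
$[\Omega_{x_1}]\odot_0\dots\odot_0[\Omega_{x_n}]=[pt]$. We use three known
results.

\begin{thm}
\label{thm:known}
(i) {\rm(Belkale--Kumar \cite[\S\S5--6]{BK})} The tuple $x$ is rigid for $G/P_I$
if and only if $c_I(x)=1$ and $x\om_s$ is balanced for all $s\notin I$.

(ii) {\rm(Belkale--Kumar \cite{BK}, Ressayre \cite{R1})} If $J=S-\{s\}$ and $x$
is rigid for $G/P_J$, then $x\om_s\in\cF(X)$.

(iii) {\rm(Ressayre \cite{R3}, Richmond \cite{Ri})} Let $x$ be rigid for
$G/P_I$, let $I\subset J$, and write $x=x'x''$ with $x'\in(W^J)^n$ and
$x''\in W_J^n$. Then $x'$ is rigid for $G/P_J$, and $x''$ is rigid for the flag
manifold $P_J/P_I$ of the Levi subgroup of $P_J$.
\end{thm}

To translate the notation, note that our class $[\Omega_{x_i}]$ is indexed in
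\cite{BK} by $w=w_0x_iw_I$. The character $\chi_w$ used there takes the value
$\ip{\rho}{\om_s-x_i\om_s}$ on $\om_s$ for $s\notin I$. This turns their
numerical condition into (\ref{eq:bal}). The inequality in (ii) appears there as
$\sum\ip{w_0x_i\om_s}{h_i}\leq0$, and we have applied the symmetry $\sharp$.

\subsection{Balanced inequalities are irredundant}

\begin{lem}[Knutson \cite{Kn}]
\label{lem:one}
If $u\in\cD_n(W)$, then $c(u)=1$.
\end{lem}

\begin{proof}
This is clear for $(w_0,e,\dots,e)$. Suppose that $s$ is a descent of $u_i$
only. The classes $[\Omega_{u_k}]$ with $k\neq i$ are pulled back from
$G/P_{\{s\}}$, and $[\Omega_{u_i}]$ pushes forward to $[\Omega_{u_is}]$. By the
projection formula, $c(u)=c_{\{s\}}(u_1,\dots,u_is,\dots,u_n)$. The tuple on the
right is the same before and after cycling the descent.
\end{proof}

The first half of the next proof is the tangent space count of Belkale and Kumar
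\cite{BK} and Purbhoo \cite{Pu}. The second half is a simple case of the product
formula of \cite{R3,Ri}.

\begin{lem}
\label{lem:count}
Let $c(u)=1$, let $s\in S$ and $J=S-\{s\}$, and write $u=xv$ with
$x\in(W^J)^n$ and $v\in W_J^n$. Then
\begin{equation}
\label{eq:defect}
\sum_i\ip{u_i\om_s}{\rho}\geq(n-2)\ip{\om_s}{\rho}.
\end{equation}
If equality holds, then $c_J(x)=1$.
\end{lem}

\begin{proof}
Take generic $g_1,\dots,g_n\in G$. By Kleiman's transversality theorem the
varieties $g_i\Omega_{u_i}\subset G/B$ meet transversally in one point, which
lies in their open cells. We move this point to the base point, and identify the
cotangent space there with $\fn=\bigoplus_{\beta>0}\fg_\beta$. The conormal
spaces of the $n$ varieties are linearly independent. The $i$-th one is a
$B$-translate of $\bigoplus_{\beta\in\Inv(u_i)}\fg_\beta$.

For $k\geq1$ let $\Phi_k=\{\beta\in\Phi:\ip{\beta}{\om_s}\geq k\}$. The
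corresponding sum of root spaces is a $B$-invariant subspace of $\fn$.
Intersecting the conormal spaces with it gives
\[
\sum_i|\Inv(u_i)\cap\Phi_k|\leq|\Phi_k| .
\]
Summing over $k$, we find that the left side of (\ref{eq:bal2}) is at most the
right side. This is (\ref{eq:defect}).

If equality holds, then it holds for $k=1$. Since $W_J$ permutes $\Phi_1$ and
$\Inv(x_i)\subset\Phi_1$, this says that $\sum\ell(x_i)=\dim G/P_J$. Therefore
also $\sum\ell(v_i)=\dim P_J/B$. The varieties $g_i\Omega_{x_i}\subset G/P_J$
meet in $c_J(x)$ points, all in their open cells. The fiber of $G/B\to G/P_J$
over any of these points is a copy of $P_J/B$, and $g_i\Omega_{u_i}$ meets it in
a translate of $\Omega_{v_i}$.

One of these fibers contains the unique point of $\bigcap g_i\Omega_{u_i}$. In
that fiber the $n$ translates meet properly and their intersection is nonempty,
so the product of the classes $[\Omega_{v_i}]$ is nonzero. Hence each of the
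$c_J(x)$ fibers contains a point of $\bigcap g_i\Omega_{u_i}$, and so
$c_J(x)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
(i) We must show that $\cF(X)=\cF_n(W)$. A member of $\cF(X)$ has the form
$u\om_s$ with $u\in\cD_n(W)$ by Proposition \ref{prop:key}, and it is balanced
by Proposition \ref{prop:normal}(ii). Conversely, let $u\in\cD_n(W)$ and let
$u\om_s$ be balanced. By Lemmas \ref{lem:one} and \ref{lem:count} we have
$u\om_s=x\om_s$ with $c_J(x)=1$. By Theorem \ref{thm:known}(i) and (ii),
$x\om_s\in\cF(X)$.

(ii) By part (i), $\cF_n(W)=\cF(X)$ and $\cF_n(W_J)=\cF(X_J)$. Property (a) is
Corollary \ref{cor:seed}. In (b), the tuple $xv\om_t$ depends on $v$ only through
$v\om_t^J$, because the stabilizer of $\om^J_t$ in $W_J$ fixes $\om_t$. So we may
assume that $v\in\cD_n(W_J)$. Then $xv\in\cD_n(W)$ by Proposition
\ref{prop:key}, and (b) follows.

Now take any set with properties (a) and (b). If it contains $\la\in\cF(X)$, then
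by Lemma \ref{lem:adj} it contains every $\la'$ adjacent to $\la$, since $\la'$
is balanced. By Proposition \ref{prop:conn} it contains all of $\cF(X)$.
\end{proof}

\begin{rem}
\label{rem:unit}
Suppose that $W$ is irreducible; the general case splits into factors. For
$u\in\cD_n(W)$, the inequality (\ref{eq:defect}) holds both for $\Phi$ and for
the dual root system. By Theorem \ref{thm:min}, equality holds for one exactly
when it holds for the other. The sum of the positive unit normals to the
reflection hyperplanes is a positive linear combination of the two vectors
$\rho$. So it may replace $\rho$ in Theorem \ref{thm:min}.
\end{rem}

\subsection{Schubert problems with one solution}

\begin{proof}[Proof of Theorem \ref{thm:schubert}]
Put $z=(w_I,e,\dots,e)$. The class $[\Omega_{x_1w_I}]$ on $G/B$ pushes forward to
$[\Omega_{x_1}]$ on $G/P_I$, so $c(xz)=c_I(x)$ by the projection formula. If
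$xz\in\cD_n(W)$ and $x\om_s$ is balanced for all $s\notin I$, then $x$ is rigid by
Lemma \ref{lem:one} and Theorem \ref{thm:known}(i).

Conversely, let $x$ be rigid. The balance conditions hold by Theorem
\ref{thm:known}(i). We prove that $xz\in\cD_n(W)$ by induction on $|S-I|$, the
case $I=S$ being trivial. Choose $s\notin I$, put $J=S-\{s\}$, and write
$x=x'x''$ as in Theorem \ref{thm:known}(iii). By induction
$x''z\in\cD_n(W_J)$, and by Theorem \ref{thm:known}(ii) we have
$x'\om_s\in\cF(X)$. Proposition \ref{prop:key} now gives
$xz=x'(x''z)\in\cD_n(W)$.
\end{proof}

\section{Examples}
\label{sec:ex}

\begin{ex}[The first steps]
Cycling only between the first two entries produces the tuples
$(w,w_0w,e,\dots,e)$. All their inequalities are balanced. Up to the symmetry
$\sharp$ they are the weak stability inequalities of \cite[\S3.8]{KLM}.

Now let $n=3$, and cycle a descent $s$ of $w$ to the third entry. We get
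$(ws,w_0w,s)$, and the inequality
\[
\ip{ws\om_s}{h_1}+\ip{w_0w\om_s}{h_2}+\ip{s\om_s}{h_3}\geq0 .
\]
Since $s\om_s=\om_s-\alpha_s^\vee$, condition (\ref{eq:bal}) reads
$\ip{-w\alpha_s^\vee}{\rho}=1$. So, in every type, this inequality is
irredundant exactly when $-w\alpha_s$ is a simple root.

For instance, take $G=SL(4,\C)$, $w=s_1s_2s_1$ and $s=s_2$. For traceless
Hermitian matrices with sum zero and decreasing spectra $a,b,c$ we obtain the
irredundant inequality
\[
a_1+a_3+b_2+b_3+c_1+c_3\geq0,
\]
which is not a weak one.
\end{ex}

\begin{ex}[A problem which is not reached]
Let $W$ be of type $B_2$. The Grassmannian of isotropic planes for $SO(5,\C)$ is
$\C\mathbb P^3$, and the cube of its hyperplane class is $[pt]$. This gives a
redundant stability inequality \cite[\S7]{KLM}. For $Sp(4,\C)$, the same triple
in $W$ gives the cube of the hyperplane class on a quadric threefold, which is
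$2[pt]$. By Lemma \ref{lem:one}, the associated tuple $(x_1w_I,x_2,x_3)$ is not
in $\cD_3(W)$. So a Schubert problem with one solution need not be reachable by
descent cycling if it is not Levi-movable.
\end{ex}

\end{document}
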